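\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}\newcommand{\rd}{\mathrm d}
\newcommand{\Ov}{\mathscr O}\newcommand{\Sv}{\mathscr S}\newcommand{\Bd}{\mathscr B}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\sR}{\mathsf R}\newcommand{\sL}{\mathsf L}
\newcommand{\sfa}{\mathsf a}\newcommand{\sfb}{\mathsf b}\newcommand{\sfc}{\mathsf c}
\newcommand{\sfd}{\mathsf d}\newcommand{\sfe}{\mathsf e}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
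\title{The joint distribution of overlaps between eigenvectors\\ of matrices with independent entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the eigenvector overlaps of a nonnormal matrix with i.i.d.\ entries. Bourgade and Dubach found the limiting law of one diagonal overlap for the complex Ginibre ensemble, and Osman showed that it is universal. We determine the joint law of all overlaps, diagonal and off-diagonal, of the eigenvalues in a microscopic window of the bulk. We prove:

(i) convergence to a universal limit, with an explicit density for any number of eigenvalues;

(ii) convergence to the same limit for real matrices, away from the real axis;

(iii) an elementary formula for two eigenvalues, with its limits at large and small separation.
\end{abstract}

\noindent\emph{Keywords:} eigenvector overlaps, condition numbers, Ginibre ensemble, universality.

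\section{Introduction}

\subsection{Matrices with independent entries.}
Let $X=(x_{ab}/\sqrt N)_{a,b=1}^N$, where the $x_{ab}$ are independent copies of a complex variable $x$ with
\begin{equation}\label{iid}
\E x=0,\qquad \E|x|^2=1,\qquad \E|x|^p\le C_p\quad\text{for all }p.
\end{equation}
A standard complex Gaussian $x$ gives the Ginibre ensemble. We fix $z_0$ with $|z_0|<1$ and assume one of
\[
\text{(C)}\ \ |\E x^2|<1,\qquad\qquad \text{(R)}\ \ x\text{ is real and }z_0\notin\mathbb R .
\]
Label the eigenvalues $\lambda_i$ by increasing distance to $z_0$, and let $w_i=\sqrt N(\lambda_i-z_0)$. For Ginibre matrices the $w_i$ converge to the Ginibre point process \cite{Gin}, which is determinantal with kernel $\pi^{-1}e^{w\bar w'-|w|^2/2-|w'|^2/2}$. Universality of this limit was proved in \cite{MO} for complex matrices and in \cite{DY,O1} for real ones. It will be recovered along the way.

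\subsection{Overlaps.}
A simple eigenvalue $\lambda_i$ has a spectral projection $P_i=R_iL_i^{\rm t}$, where $R_i,L_i$ are right and left eigenvectors with $L_i^{\rm t}R_i=1$. The overlaps and their rescaled versions are
\[
\Ov_{ij}=\Tr P_iP_j^*=(R_j^*R_i)(L_j^*L_i),\qquad \Sv_{ij}=\frac{\Ov_{ij}}{N(1-|z_0|^2)} .
\]
We set them to $0$ when $\lambda_i$ or $\lambda_j$ is multiple. The condition number of $\lambda_i$ is $\Ov_{ii}^{1/2}$, and the matrix $(\Ov_{ij})$ is the covariance of the first order response of the eigenvalues to Gaussian noise.

\subsection{Earlier work on overlaps.}
Chalker and Mehlig \cite{CM} computed the mean overlaps of Ginibre matrices. The main theorem of Bourgade and Dubach \cite[Theorem 1.1]{BD} states that one rescaled diagonal overlap converges to $1/\gamma_2$, where $\gamma_2$ has density $ue^{-u}$ on $\mathbb R_+$. They also found the second moments of the overlaps of two eigenvalues. Fyodorov \cite{F} gave another proof of the limit law, and treated the edge and the real eigenvalues of real Ginibre matrices. Further expectations are computed in \cite{ATTZ,CR,WCF}, and by the replica method in \cite{CXR}. The angle between two right eigenvectors is studied in \cite{BZ,BD}.

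For general entries, the order of magnitude of $\Ov_{ii}$ was found in \cite{CEHS,EJ}. The strongest distributional result that we know is due to Osman \cite{O2}. He proved universality of the law of one eigenvalue together with its diagonal overlap, in the bulk and at the edge, for complex matrices and for real eigenvalues of real matrices. He notes that the law for nonreal eigenvalues of real matrices is unknown. Cipolloni, Erd\H os and Xu \cite{CEX} proved an optimal upper bound on $\Ov_{ij}$, and record the universality of off-diagonal overlaps as an open conjecture. To our knowledge, neither the law of $\Ov_{12}$ nor the joint law of $\Ov_{11},\Ov_{22}$ has been identified, even in the Gaussian case.

\subsection{Main results.}
Let $T,q$ be complex $k\times k$ matrices. Suppose that $q$ is invertible and that $T$ has distinct eigenvalues $w_1,\dots,w_k$, with spectral projections $\Pi_i$. Set
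\[
T'=qTq^{-1},\qquad Z={\rm diag}(w_1,w_1,\dots,w_k,w_k),\qquad \Sv_{ij}(T,q)=\Tr\big(\Pi_i(q^*q)^{-1}\Pi_j^*\big).
\]
With $\|\cdot\|$ the Hilbert--Schmidt norm and $\rd\Omega$ the Haar probability measure, define
\begin{align}
\mathcal I(T,q)&=\int_{{\rm U}(2k)}e^{\Tr Z\Omega Z^*\Omega^*}\det\Big(qq^*\otimes1+(T'\otimes1-1\otimes Z)(T'\otimes1-1\otimes\Omega Z\Omega^*)^*\Big)\rd\Omega,\notag\\
\rho_k(T,q)&=c_k\,\frac{e^{-\|T\|^2-\|T'\|^2-\|q\|^2}}{|\det q|^{2k}}\,\mathcal I(T,q),\qquad c_k=\pi^{-2k^2}\prod_{j=0}^{k-1}\frac{j!}{(j+k)!}.\label{rho}
\end{align}

\begin{theorem}[Joint distribution of overlaps]\label{main}
Assume \eqref{iid}, and (C) or (R). There is a random array $(w_i^\infty,\Sv_{ij}^\infty)_{i,j\ge1}$, whose law depends neither on $x$ nor on $z_0$, such that for every $n$
\[
(w_i,\Sv_{ij})_{i,j\le n}\ \overset{\rm(d)}{\longrightarrow}\ (w^\infty_i,\Sv^\infty_{ij})_{i,j\le n}\qquad\text{as }N\to\infty .
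\]
The $w_i^\infty$ form the Ginibre point process, and the law of the array is determined by the following formula. Let $f$ be a bounded continuous function of $k$ points and their overlaps, invariant under relabelling and vanishing when $\max|w_i|$ is large. Then
\begin{equation}\label{corr}
\lim_{N\to\infty}\E\sum_{|I|=k}f\big((w_i,\Sv_{ij})_{i,j\in I}\big)=\int f\big((w_i,\Sv_{ij}(T,q))_{i,j\le k}\big)\,\rho_k(T,q)\,\rd T\,\rd q,
\end{equation}
and the right hand side is the expectation of the same sum for the limiting array.
\end{theorem}

For $k=1$ we have $\rho_1=\pi^{-2}|q|^2e^{-|q|^2}$ and $\Sv_{11}=|q|^{-2}$, which is the law $1/\gamma_2$. Under (R) this case is already new. For $k=2$ the unitary integral reduces to an elementary one. Conditioning is understood in the sense of Palm measures.

\begin{theorem}[Overlaps of two eigenvalues]\label{pair}
In the limiting array, condition on two eigenvalues at $w_1,w_2$, and let $r=|w_1-w_2|^2$. Their overlaps are distributed as
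\begin{equation}\label{pairS}
\Sv_{11}=\frac{1+|b|^2/r}{p_1},\qquad \Sv_{22}=\frac{1+|a|^2/r}{p_2},\qquad \Sv_{12}=-\frac{\bar ab}{r\sqrt{p_1p_2}},
\end{equation}
where $(p_1,p_2,a,b)\in\mathbb R_+^2\times\C^2$ has density
\begin{equation}\label{pairD}
\frac{p_1p_2\,e^{-p_1-p_2-|a|^2-|b|^2-|\sqrt{p_1}a-\sqrt{p_2}b|^2/r}}{2\pi^2(1-e^{-r})}\int_0^1\!\!\int_0^1(x-y)^2e^{-r(2-x-y)}g(x)g(y)\,\rd x\,\rd y,
\end{equation}
\[
g(x)=p_1p_2+xp_1(r+|a|^2)+xp_2(r+|b|^2)+2(1-x)\sqrt{p_1p_2}\re(a\bar b)+(xr+|a|^2)(xr+|b|^2).
\]
\end{theorem}

\begin{corollary}[Distant and colliding eigenvalues]\label{limits}
In the setting of Theorem \ref{pair},
\[
(\Sv_{11},\Sv_{22},r\Sv_{12})\underset{r\to\infty}{\overset{\rm(d)}\longrightarrow}\Big(\frac1{\gamma_2},\frac1{\gamma_2'},\frac{\mathscr N\mathscr N'}{\sqrt{\gamma_2\gamma_2'}}\Big),\qquad
r(\Sv_{11},\Sv_{22},\Sv_{12})\underset{r\to0}{\overset{\rm(d)}\longrightarrow}(u,u,-u).
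\]
Here $\gamma_2'$ is a copy of $\gamma_2$, the variables $\mathscr N,\mathscr N'$ are standard complex Gaussians, all four are independent, and $u$ has density $3(1+u)^{-4}$ on $\mathbb R_+$.
\end{corollary}

The values $\E u=1/2$ and $\E u^2=1$ agree with the moment formulas of \cite{CM,BD} at small separation.

Theorem \ref{main} settles the universality of overlaps for bulk eigenvalues at microscopic distance. It does not cover centers approaching the edge, which \cite{BD,O2} allow for one diagonal overlap, nor the real axis for real matrices. Mesoscopic distances appear only through the iterated limit of Corollary \ref{limits}, and we give no rate of convergence.

\subsection{About the proofs.}
Section \ref{sec:gauss} treats matrices with a small Gaussian component. The partial Schur decomposition was used in \cite{EKS,F}, and its asymptotic analysis for such matrices is due to Maltsev and Osman \cite{MO}. We follow them in combining a Gaussian approximation of Schur vectors with a duality for characteristic polynomials. Related Kac--Rice formulas appear in \cite{F25,Han}. The new point is to use the right and the left invariant subspaces of $k$ eigenvalues together as coordinates. All overlaps then become functions of two $k\times k$ matrices, and the expectation that remains is a positive moment of determinants.

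Section \ref{sec:univ} removes the Gaussian component by moment matching \cite{TV15}, with an interpolation as in \cite{KY}. The overlaps are encoded by the norms of $\sum\varphi(w_i)P_i$, which are integrals of the resolvent. Subharmonicity controls the singularities of these integrals. Real matrices are compared directly with complex ones. Their second moments do not match, and the resulting term is bounded with the estimate of \cite{CEX}. Section \ref{sec:pair} contains the calculation for two eigenvalues. Section \ref{sec:apriori} states the results that we quote and derives the a priori bounds.

\subsection{Notations and conventions.}
We write $\langle M\rangle=N^{-1}\Tr M$, and $\|M\|_{\rm op}$ for the operator norm. Lebesgue measure on Hermitian matrices is $\prod_i\rd M_{ii}\prod_{i<j}\rd^2M_{ij}$, and $\delta$ is the corresponding Dirac function. An event is \emph{overwhelming} if it has probability at least $1-N^{-D}$ for every $D$ and large $N$. We write $Y\prec Y'$, or $Y=O_\prec(Y')$, if $|Y|\le N^\xi Y'$ is overwhelming for every $\xi>0$. The letter $K$ denotes deterministic quantities with $1\le K\le N^{o(1)}$. Like the constants $C$, they may change from line to line. The constant in an exponent $C\e$ never depends on $\e$.

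\section{Gaussian divisible matrices}\label{sec:gauss}

\begin{proposition}\label{div}
Let $t\to0$ with $t=N^{-o(1)}$. Let $X'$ satisfy \eqref{iid}, with an entry law that may depend on $N$, and let $G$ be an independent complex Ginibre matrix. Then the conclusions of Theorem \ref{main} hold for $(X'+\sqrt tG)/\sqrt{1+t}$.
\end{proposition}

\subsection{An exact formula.}
Let $H$ be deterministic, $A=H+\sqrt tG$ and $\beta=N/t$. Denote the eigenvalues of $A$ by $\zeta_i$. For a set $I$ of $k$ eigenvalues, let the $N\times k$ matrices $V,U$ be orthonormal frames of its right and left invariant subspaces. They define $T,T',q$ through
\[
AV=VT,\qquad U^*A=T'U^*,\qquad q=U^*V,\qquad\text{so that }T'=qTq^{-1}.
\]
For $i,j\in I$ we have $P_i=V\Pi_iq^{-1}U^*$, hence $\Ov_{ij}=\Sv_{ij}(T,q)$. A function of $(T,q)$ is \emph{invariant} if it is unchanged by $(T,q)\mapsto(u^*Tu,u'qu)$ for unitary $u,u'$. In polar coordinates $M=\Omega(M^*M)^{1/2}$ on $\C^{k\times k}$,
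\[
\rd M=\omega_k\,\rd(M^*M)\,\rd\Omega,\qquad \omega_k=\pi^{k(k+1)/2}\Big/\prod_{j<k}j!.
\]

\begin{lemma}\label{exact}
Let
\[
\cM_0(\zeta)=\begin{pmatrix}A-\zeta&V\\V^*&0\end{pmatrix},\qquad
\cM(\zeta)=\begin{pmatrix}A-\zeta&V&U\\(T'-\zeta)U^*&q&0\\V^*&0&0\end{pmatrix},
\]
and $S=\|HV-VT\|^2+\|U^*H-T'U^*\|^2-\|U^*HV-qT\|^2$. For invariant $h\ge0$,
\begin{align}
\E\sum_{|I|=k}h(T)&=\frac{(\beta/\pi)^{Nk}}{\omega_k}\int h\,e^{-\beta\|HV-VT\|^2}\,\E\prod_{i=1}^k|\det\cM_0(\zeta_i)|^2\,\delta(V^*V-1)\,\rd V\rd T,\label{one}\\
\E\sum_{|I|=k}h(T,q)&=\frac{(\beta/\pi)^{2Nk-k^2}}{\omega_k^2}\int\frac{h\,e^{-\beta S}}{|\det q|^{2k}}\,\E\prod_{i=1}^k|\det\cM(\zeta_i)|^4\,\delta(V^*V-1)\delta(U^*U-1)\,\rd V\rd U\rd T.\label{two}
\end{align}
On the right, $q=U^*V$, $T'=qTq^{-1}$, the $\zeta_i$ are the eigenvalues of $T$, and $\E$ acts on $G$ with $U,V,T$ fixed.
\end{lemma}

\begin{proof}
Normalize the invariant measure $\rd\mathcal V$ on the Grassmannian so that it is $\det(1+YY^*)^{-N}\rd Y$ in the chart $Y\mapsto{\rm span}(V+V_\perp Y^*)$. It is the image of $\omega_k^{-1}\delta(V^*V-1)\rd V$.

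In the basis $(V,V_\perp)$ we have $A=\left(\begin{smallmatrix}T&B\\0&A'\end{smallmatrix}\right)$. Moving $V$ by $V_\perp\rd Y^*$ changes the lower left block by $\rd Y^*T-A'\rd Y^*$. Hence
\[
\rd A=|J|^2\,\rd\mathcal V\,\rd T\,\rd B\,\rd A',\qquad J=\prod_{i=1}^k\det(A'-\zeta_i).
\]
The determinant of $\cM_0(\zeta)$ depends on $A$ only through $A'$, and has modulus $|\det(A'-\zeta)|$. Integrating the density $(\beta/\pi)^{N^2}e^{-\beta\|A-H\|^2}$ over $B$ gives \eqref{one}.

The left invariant subspace is $\mathcal U={\rm span}(V+V_\perp Y^*)$, where $B=TY-YA'$. Since $\det(1+YY^*)=|\det q|^{-2}$, we get $\rd B=|J|^2|\det q|^{-2N}\rd\mathcal U$. Given $\mathcal U,\mathcal V,T$, the free part of $A$ is $A''=U_\perp^*AV_\perp$, and $A'=V_\perp^*U_\perp A''+{\rm const}$. As $|\det V_\perp^*U_\perp|=|\det q|$, we have $\rd A'=|\det q|^{2(N-k)}\rd A''$. Therefore
\[
\rd A=|J|^4|\det q|^{-2k}\,\rd\mathcal V\,\rd\mathcal U\,\rd T\,\rd A'',\qquad \|A-H\|^2=S+\|A''-U_\perp^*HV_\perp\|^2 .
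\]
Finally, write $A-\zeta$ with rows in the basis $(U,U_\perp)$ and columns in the basis $(V,V_\perp)$, and factor $T-\zeta$ out of the first block column. This gives
\[
|\det(A'-\zeta)|=\left|\det\begin{pmatrix}q&(T'-\zeta)U^*V_\perp\\U_\perp^*V&U_\perp^*(A-\zeta)V_\perp\end{pmatrix}\right|=|\det\cM(\zeta)|.
\]
With $U,V,T$ fixed, the last expression depends on its upper left block $A-\zeta$ only through $A''$. This proves \eqref{two}.
\end{proof}

\subsection{The bulk limit.}
From now on $H=X'-\sqrt{1+t}\,z_0$, so that $\zeta_i=\sqrt{(1+t)/N}\,w_i$. Let $\sR=(H^*H+\theta)^{-1}$ and $\sL=(HH^*+\theta)^{-1}$, where $\theta>0$ solves $t\langle\sR\rangle=1$. Set
\begin{gather*}
\sfa=\langle H\sR\rangle,\quad\sfb=\langle\sR^2\rangle,\quad\sfc=\langle H\sR^2\rangle,\quad\sfd=\langle\sL\sR\rangle,\quad\sfe=\langle(H\sR)^2\rangle,\quad\sigma=\theta\sfd+|\sfc|^2/\sfb,\\
\Gamma=e^{-\beta\theta}\det(H^*H+\theta),\qquad\psi(M)=N\re\Big(2\bar\sfa\Tr M+\overline{(\sfe-\sfc^2/\sfb)}\,\Tr M^2\Big).
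\end{gather*}
We will often use $H\sR=\sL H$, $H\sR H^*=1-\theta\sL$ and $H^*\sL H=1-\theta\sR$. By Lemma \ref{param}, on an overwhelming event $\theta$ exists, $\|H\|_{\rm op}\le C$, the Gram matrix of $1,H,H^*$ for $\langle\cdot\rangle$ is bounded below, and uniformly
\begin{equation}\label{par}
\theta/t^2\to1-|z_0|^2,\qquad\theta\sfd\to1,\qquad|\sfc|^2/\sfb\to0 .
\end{equation}
The complementary event is negligible, because our sums have at most $N^k$ terms. We condition on such an $H$. The rescaled variables are
\[
\hat T=\sqrt{N\sigma}\,T,\qquad\hat T'=\sqrt{N\sigma}\,T',\qquad\hat q=\sqrt{N\theta/(t^2\sigma)}\;q .
\]

\begin{proof}[Proof of Proposition \ref{div}]
Fix $k$, $R\ge1$ and a small $\e>0$. Let $h(\hat T,\hat q)$ be bounded and invariant, and vanish unless all eigenvalues of $T$ satisfy $|\zeta_i|\le R/\sqrt N$. We evaluate $\E\sum_Ih$.

\step{First step: truncation.} At a cost $o(1)$, we may restrict the sum to the domain
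\[
\mathcal D=\{\|T\|\le N^{-1/2+\e},\ \|T'\|\le N^{-1/2+\e},\ \|q^{-1}\|\le N^{1/2+\e}\}.
\]
For $T$ this is Lemma \ref{tail}, and for $T'$ it is the same lemma applied to $A^*$. Moreover $\|q^{-1}\|=\|\sum_IP_i\|\le\sum_I\Ov_{ii}^{1/2}$. By \eqref{bkms}, the probability that $\Ov_{ii}>N^{1+\e}$ for some $|\zeta_i|\le R/\sqrt N$ is at most $KN^{-\e}$. This suffices, since the number of eigenvalues in this disk is $O_\prec(1)$ by Lemma \ref{reg}.

\step{Second step: Gaussian frames.} Let $\E_{\rm g}$ be the expectation under which the columns of $V$ and $U$ are independent centered complex Gaussian vectors, with covariances $\beta^{-1}\sR$ and $\beta^{-1}\sL$ respectively. With $m=U^*HV$, the restriction of \eqref{two} to $\mathcal D$ equals
\begin{gather}
\frac{(\pi/\beta)^{k^2}}{\omega_k^2\,\Gamma^{2k}}\int\E_{\rm g}\Big[\delta(V^*V-1)\delta(U^*U-1)\frac{h1_{\mathcal D}\,e^{\mathcal E}}{|\det q|^{2k}}\,\E\prod_i|\det\cM(\zeta_i)|^4\Big]\rd T,\label{gf}\\
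\mathcal E=\beta\Big(2\re\Tr(T^*V^*HV+T'^*U^*HU)-\|T\|^2-\|T'\|^2+\|m-qT\|^2\Big).\notag
\end{gather}
For $B\in\{1,H,\sR,\sL,H\sR,H^*\sL\}$, the forms $V^*BV$, $U^*BU$, $U^*BV$ have means $t\langle B\sR\rangle$, $t\langle B\sL\rangle$, $0$. Let $Y$ be the vector of real coordinates of these forms, centered and multiplied by $\sqrt N$. Let $Y_0$ be the subvector coming from $B\in\{1,H\}$, where the Hermitian matrices $V^*V$, $U^*U$ have $k^2$ coordinates each. The Laplace transform of Gaussian quadratic forms gives $\E_{\rm g}e^{s|Y|}\le Ce^{Ks^2}$ for $0\le s\le\sqrt N/K$.

We claim that $\{|Y|>N^{2\e}\}$ contributes $O(e^{-N^{3\e}})$ to \eqref{gf}. On $\mathcal D$, using $\|q\|_{\rm op}\le1$,
\[
\mathcal E\le2\psi(T)+\beta\|m\|^2+KN^\e(N^\e+|Y|).
\]
By Lemma \ref{dets}(i), the determinant factor is at most $e^K\Gamma^{2k}e^{-2\psi(T)}$. Also $|\det q|^{-1}\le N^C$. In the resulting upper bound, polar decomposition lets us replace the Dirac functions by $N^C$ times the indicator of the shell $\|V^*V-1\|,\|U^*U-1\|\le N^{-3}$. Indeed, across this shell $Y$, the exponents and the logarithm of the Jacobian vary by $o(1)$. Given $V$ in the shell, the rows of $m$ are independent Gaussian vectors, with covariance of norm
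\[
\beta^{-1}\|V^*(1-\theta\sR)V\|_{\rm op}\le\beta^{-1}(1-1/K).
\]
So $e^{\beta\|m\|^2}$, restricted to the shell, has norm at most $K$ in $L^{1+1/K'}$ for some $K'=N^{o(1)}$. H\"older's inequality bounds the contribution by $\exp(KN^{2\e}-N^{4\e}/K)$, which proves the claim.

On $\{|Y|\le N^{2\e}\}$ we may replace $\|m-qT\|^2$ by $\|m\|^2$, with relative error $O(N^{-1/2+C\e})$, and Lemma \ref{dets}(ii) gives
\begin{equation}\label{ferm}
\E\prod_i|\det\cM(\zeta_i)|^4=2^k\omega_{2k}\Big(\frac{t^2\sfb\sigma}\pi\Big)^{2k^2}\Gamma^{2k}e^{-2\psi(T)}\Big(\mathcal I(\hat T,\hat q)+O(N^{-1/2+C\e})\Big).
\end{equation}
The main term and the error bound now depend on the frames only through $Y_0$. By the tail estimate just proved, we may replace the restriction $|Y|\le N^{2\e}$ by $|Y_0|\le N^{2\e}$.

The covariance of $Y_0$ is at least $1/K$. This follows from the lower bound on the Gram matrix of $1,H,H^*$ and from $\sR,\sL\ge1/C$. Lemma \ref{llt} thus replaces the density of $Y_0$ by the Gaussian density with the same covariance, with relative error $O(N^{-1/2+C\e})$. The same H\"older estimate then removes the restriction on $|Y_0|$ in the Gaussian integral.

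\step{Third step: the Gaussian integral.} The groups $(V^*V,V^*HV)$, $(U^*U,U^*HU)$ and $(q,m)$ are uncorrelated, so they are independent in this approximation. For the first one, the bilinear covariance is
\[
{\rm Cov}(\Tr MV^*BV,\Tr M'V^*B'V)=\frac{t^2}N\Tr(MM')\,\langle B\sR B'\sR\rangle .
\]
The density of $V^*V$ at $1$ is therefore $2^{-k/2}(\pi t^2\sfb/N)^{-k^2/2}$. Given $V^*V=1$, the matrix $V^*HV$ has mean $t\sfa$, and its covariance is obtained by replacing $H$ with $H_0=H-\sfc/\sfb$. We have $\langle(H_0\sR)^2\rangle=\sfe-\sfc^2/\sfb$ and $\langle H_0\sR H_0^*\sR\rangle=1/t-\sigma$. Hence
\[
\exp\big(2\beta\re\Tr T^*V^*HV-\beta\|T\|^2\big)\quad\text{has conditional mean}\quad e^{\psi(T)-\|\hat T\|^2}.
\]
The second group gives the same density and the factor $e^{\psi(T')-\|\hat T'\|^2}$, and $\psi(T')=\psi(T)$.

The $k^2$ pairs $(q_{ij},m_{ij})$ are independent circular Gaussian vectors, with
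\[
\E|q_{ij}|^2=\frac{t^2\sfd}N,\qquad\E\, m_{ij}\bar q_{ij}=\frac{t^2\sfc}N,\qquad\E|m_{ij}|^2=\frac{1-t\theta\sfb}\beta .
\]
The weight $e^{\beta|m_{ij}|^2}$ has mean $(t\theta\sfb)^{-1}$, and it changes the variance of $q_{ij}$ to $\frac{t^2}N(\sfd+\frac{|\sfc|^2}{\theta\sfb})=\frac{t^2\sigma}{N\theta}$. Integrating out $m$ thus leaves the measure $(\pi t\theta\sfb)^{-k^2}e^{-\|\hat q\|^2}\rd\hat q$. Finally,
\[
|\det q|^{-2k}\rd T=\big(\theta/(t^2\sigma^2)\big)^{k^2}|\det\hat q|^{-2k}\rd\hat T .
\]
We multiply these factors with \eqref{ferm} and the prefactor in \eqref{gf}. The terms $\Gamma$, $\psi$ and $2^k$ cancel. The remaining constant is
\[
\frac{\omega_{2k}}{\omega_k^2}\Big(\frac{\pi t}N\cdot\frac N{\pi t^2\sfb}\cdot\frac1{\pi t\theta\sfb}\cdot\frac\theta{t^2\sigma^2}\cdot\frac{t^4\sfb^2\sigma^2}{\pi^2}\Big)^{k^2}=\frac{\omega_{2k}}{\omega_k^2\,\pi^{3k^2}}=c_k .
\]
On $\mathcal D$, both $\|\hat T\|$ and $\|\hat q^{-1}\|$ are at most $N^{C\e}$, so the errors integrate to $O(N^{-1/2+C\e})$. We have proved
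\begin{equation}\label{asym}
\E\sum_{|I|=k}h1_{\mathcal D}=\int h1_{\mathcal D}\,\rho_k(\hat T,\hat q)\,\rd\hat T\rd\hat q+o(1).
\end{equation}

\step{Fourth step: the limiting array.} In the rescaled variables, $\mathcal D$ eventually contains any compact subset of $\{\det\hat q\neq0\}$. Taking $h\ge0$ in \eqref{asym} shows that $\rho_k\ge0$. Next take $X'$ to be a Ginibre matrix, so that $(X'+\sqrt tG)/\sqrt{1+t}$ is one too. We find that $\rho_k$ is integrable when the $w_i$ are bounded, and that its marginal in the $w_i$ is $1/k!$ times the Ginibre correlation function. For general $X'$ we have $\Ov_{ij}=\frac{N\theta}{t^2\sigma}\Sv_{ij}(\hat T,\hat q)$, so \eqref{corr} follows from \eqref{par}, \eqref{asym} and dominated convergence.

The mass of $\rho_k$ on $\{\max|w_i|\le R\}$ is at most $R^{2k}/k!$, by Hadamard's inequality. Let $F\ge0$ be a bounded continuous symmetric function of $n$ points and their overlaps. Its expectation, on the event that the disk of radius $R$ contains exactly these $n$ points, is
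\[
\sum_{j\ge0}(-1)^j\,\E\sum_{|I|=n+j}\ \sum_{I'\subset I,\,|I'|=n}F(I'),
\]
where $I$ ranges over sets of points in the disk. The partial sums are alternately upper and lower bounds, and each term converges by \eqref{corr}. So the configuration in the disk converges in law, together with its overlaps, to a limit determined by the $\rho_k$. These limits are consistent as $R$ varies. The Ginibre process has infinitely many points, with distinct moduli, so the labelled arrays converge too.
\end{proof}

\subsection{Determinants and quadratic forms.}
We now prove the three lemmas used above. For $p\times p$ matrices $Q,Z$ let
\[
\mathbb H(Q,Z)=\begin{pmatrix}H-Z&-Q\\Q^*&H^*-Z^*\end{pmatrix},
\]
where each block acts on $\C^N\otimes\C^p$. The singular values of $\mathbb H(Q,0)$ are the numbers $(s_i(H)^2+s_\alpha(Q)^2)^{1/2}$, each taken twice. Moreover $\det\mathbb H(Q,0)=\det(H^*H+Q^*Q)$ and
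\begin{equation}\label{inv}
\mathbb H(Q,0)^{-1}=\begin{pmatrix}H^*(HH^*+QQ^*)^{-1}&Q(H^*H+Q^*Q)^{-1}\\-Q^*(HH^*+QQ^*)^{-1}&H(H^*H+Q^*Q)^{-1}\end{pmatrix}.
\end{equation}
Write $Q=\Omega(\theta+W)^{1/2}$. If $\|W\|+\|Z\|\le N^{-1/6}$, then $\|\mathbb H^{-1}\|_{\rm op}\le K$. Taylor expansion, with \eqref{inv} and $N\langle\sR\rangle=\beta$, gives
\begin{multline}\label{taylor}
\log\det\mathbb H(Q,Z)-\beta\|Q\|^2=p\log\Gamma-\frac{N\sfb}2\Tr W^2+N\Tr W(\bar\sfc\,\Omega^*Z\Omega+\sfc Z^*)\\
-N\re(2\bar\sfa\Tr Z+\bar\sfe\Tr Z^2)+N\theta\sfd\Tr Z\Omega Z^*\Omega^*+O\big(KN(\|W\|+\|Z\|)^3\big).
\end{multline}

\begin{lemma}\label{dets}
(i) For $\alpha\le p$ let $|\zeta_\alpha|\le R/\sqrt N$, and let $\cM_\alpha$ be obtained by bordering $A-\zeta_\alpha$ with a bounded number of deterministic rows and columns of bounded norm. With $Z={\rm diag}(\zeta_\alpha)$,
\[
\E\prod_\alpha|\det\cM_\alpha|^2\le e^K\Gamma^pe^{-\psi(Z)}.
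\]
(ii) If $U,V$ are orthonormal frames with $|Y|\le N^{2\e}$, $(T,q)\in\mathcal D$ and all $|\zeta_i|\le R/\sqrt N$, then \eqref{ferm} holds.
\end{lemma}

\begin{proof}
We start from the duality (see e.g.\ \cite{Gre,MO})
\begin{equation}\label{dual}
\E\prod_\alpha|\det\cM_\alpha|^2=(\beta/\pi)^{p^2}\int_{\C^{p\times p}}e^{-\beta\|Q\|^2}\det\mathbb M(Q)\,\rd Q .
\end{equation}
Here $\mathbb M(Q)$ is $\mathbb H(Q,Z)$, with the borders of the $\cM_\alpha$ attached to its first diagonal block and their adjoints attached to the second. To verify \eqref{dual}, write $\det\cM_\alpha$ and $\det\cM_\alpha^*$ as Berezin integrals over fields $\phi_\alpha$ and $\chi_\alpha$. Averaging over $G$ produces $\exp(-\beta^{-1}\sum_{\alpha,\gamma}(\bar\phi_\alpha\cdot\chi_\gamma)(\bar\chi_\gamma\cdot\phi_\alpha))$, with scalar products over the first $N$ coordinates. Averaging over $Q$ produces the same factor.

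Let $\mu_\alpha$ be the eigenvalues of $Q^*Q$. Bordering is a perturbation of bounded rank, so interlacing of singular values gives
\[
|\det\mathbb M|\le(N+\|Q\|)^C\prod_j\Big(s_j(\mathbb H(Q,0))+\frac R{\sqrt N}\Big)\le(N+\|Q\|)^C\prod_\alpha\det\Big(H^*H+\mu_\alpha+C\frac{1+\sqrt{\mu_\alpha}}{\sqrt N}\Big).
\]
The convex function $\mu/t-N^{-1}\log\det(H^*H+\mu)$ attains its minimum $-N^{-1}\log\Gamma$ at $\theta$, and its second derivative is at least $1/C$ on $(0,2]$. So the region $\|W\|>N^{-1/5}$ contributes at most $\Gamma^pe^{-N^{3/5}/C}$ to \eqref{dual}. This is negligible because $|\psi(Z)|\le K\sqrt N$. In the remaining region, $\det\mathbb M$ is $\det\mathbb H$ times the determinant of a Schur complement of bounded dimension, with entries $O(K)$. Now \eqref{taylor} proves (i), and shows that only $\|W\|\le N^{-1/2+\e}$ matters in (ii).

For (ii), take $p=2k$ with each $\zeta_i$ repeated twice, and let $\Lambda=T'\otimes1-1\otimes Z$. The added columns are $V,U$ in the first block and $U\Lambda^*,V$ in the second. The added rows are $\Lambda U^*,V^*$ in the first block and $V^*,U^*$ in the second. In the Schur complement we replace $\mathbb H^{-1}$ by \eqref{inv} at $Q=\sqrt\theta\,\Omega$, and then each quadratic form in $U,V$ by its mean, keeping the corner entries $q,q^*$. The result is
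\[
\begin{pmatrix}q&-t\bar\sfc\Lambda&-t\sfd\Lambda Q\Lambda^*&0\\-t\bar\sfc&0&0&-t\sfb Q\\t\sfd Q^*&0&q^*&-t\sfc\\0&t\sfb Q^*&-t\sfc\Lambda^*&0\end{pmatrix}.
\]
After multiplying the first block row and the third block column by $\sqrt N$, all entries are $O(N^{C\e})$ and all errors are $O(N^{-1/2+C\e})$. Eliminating the second and fourth block rows and columns, we find the determinant
\[
(t^2\sfb^2\theta)^{2k^2}\det\begin{pmatrix}q&-\frac{t\sigma}\theta\Lambda Q\Lambda^*\\\frac{t\sigma}\theta Q^*&q^*\end{pmatrix}
=\Big(\frac{t^4\sfb^2\sigma}N\Big)^{2k^2}\det\big(\hat q\hat q^*+N\sigma\Lambda\Omega\Lambda^*\Omega^*\big),
\]
where we used that $q^*$ commutes with $Q^*$. The last determinant is the one in $\mathcal I(\hat T,\hat q)$.

It remains to use $\rd Q=\omega_{2k}\rd W\rd\Omega$ and to integrate the exponential of \eqref{taylor} over $W$. This gives
\[
2^k\Big(\frac\pi{N\sfb}\Big)^{2k^2}\Gamma^{2k}\exp\big(-\psi(Z)+N\sigma\Tr Z\Omega Z^*\Omega^*\big),
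\]
and $\psi(Z)=2\psi(T)$. By \eqref{par}, the integral of the modulus is at most $C(N\sfb)^{-2k^2}\Gamma^{2k}e^{-\psi(Z)}$. The errors therefore have the size stated in \eqref{ferm}.
\end{proof}

\begin{lemma}\label{tail}
The expected number of sets $I$ with $|\zeta_i|\le R/\sqrt N$ for $i\in I$ and $\|T\|>N^{-1/2+\e}$ tends to $0$.
\end{lemma}

\begin{proof}
We may assume $\|T\|\le C$, since $\|A\|_{\rm op}\le C$ is overwhelming. Replacing the Dirac function by a shell of width $N^{-3}$, and then integrating over all $V$,
\[
(\beta/\pi)^{Nk}\int e^{-\beta\|HV-VT\|^2}\delta(V^*V-1)\,\rd V\le N^Ce^{k\beta\theta-\mathcal F(T)},
\]
where $\mathcal F(T)=\log\det\big((H-T^{\rm t})(H-T^{\rm t})^*+\theta\big)=\log\det\mathbb H(\sqrt\theta,T^{\rm t})$. As $\mathcal F$ is invariant under unitary conjugation, we may take $T$ upper triangular.

For $v\in\C$ let $T_v=(v^{j-i}T_{ij})_{i\le j}$. The function $v\mapsto\mathcal F(T_v)$ is radial by unitary invariance. It is subharmonic, because by the Cauchy--Binet formula it is the logarithm of a sum of squared moduli of polynomials. So it increases with $|v|$. Choose $v\in(0,1)$ with $\|T_v\|=N^{-1/2+\e}$. Then \eqref{taylor} and \eqref{par} give
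\[
\mathcal F(T)-k\beta\theta\ge\mathcal F(T_v)-k\beta\theta\ge k\log\Gamma-\psi(T)+N^{2\e}/2 .
\]
By Lemma \ref{dets}(i) and \eqref{one}, the expected number is at most $e^{K-N^{2\e}/2}$.
\end{proof}

\begin{lemma}\label{llt}
Let $\xi$ be a standard complex Gaussian vector of dimension $O(N)$. Let $B_1,\dots,B_d$ be Hermitian, with $\|B_\alpha\|_{\rm op}\le K$ and $\Sigma=(N^{-1}\Tr B_\alpha B_\gamma)\ge1/K$. On $|y|\le N^{2\e}$, the density of $(N^{-1/2}(\xi^*B_\alpha\xi-\Tr B_\alpha))_\alpha$ is $1+O(N^{-1/2+7\e})$ times that of $\mathscr N(0,\Sigma)$.
\end{lemma}

\begin{proof}
For complex $|s|\le\sqrt N/K$, the logarithm of the Laplace transform is
\[
\phi(s)=-\log\det(1-N^{-1/2}s\cdot B)-N^{-1/2}\Tr s\cdot B=\tfrac12s^{\rm t}\Sigma s+O(K|s|^3N^{-1/2}).
\]
With $s=\Sigma^{-1}y$, the density is $(2\pi)^{-d}\int_{\mathbb R^d}e^{\phi(s+iu)-(s+iu)\cdot y}\rd u$. The region $|u|\le N^{2\e}$ gives the stated asymptotics. At least $N/K$ eigenvalues of $u\cdot B$ exceed $|u|/K$ in modulus. Hence $|e^{\phi(s+iu)-\phi(s)}|\le(1+|u|^2/(KN))^{-N/K}$, and the remaining region is negligible.
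\end{proof}

\section{Universality}\label{sec:univ}

\subsection{Regularized statistics.}
Write $z=z_0+w/\sqrt N$, with $w$ in a fixed disk $\Bd$, and let $s_1\le s_2\le\dots$ be the singular values of $X-z$. Define
\[
\cG(w,\eta)=\begin{pmatrix}-i\eta&X-z\\(X-z)^*&-i\eta\end{pmatrix}^{-1},\qquad\cL_\eta=\sum_j\log(s_j^2+\eta^2),\qquad h_\eta=\cL_\eta-\cL_0 .
\]
The lower left block of $\cG$ is $\mathcal R_\eta=(X-z)^*((X-z)(X-z)^*+\eta^2)^{-1}$. Take $\eta=N^{-1-\e}$. For smooth $\varphi$ supported in $\Bd$, let
\[
y_\varphi=\frac1{4\pi}\int\Delta\varphi\,\cL_\eta\,\rd^2w,\qquad u_\varphi=\Big\|\frac1{\pi N}\int\bar\partial\varphi\,\mathcal R_\eta\,\rd^2w\Big\|^2 .
\]
At $\eta=0$ these equal $\sum\varphi(w_i)$ and $N^{-1}\|\sum\varphi(w_i)P_i\|^2$, by the formulas of Green and Cauchy--Pompeiu. The second identity requires the eigenvalues in $\Bd$ to be simple. We also use the positive block diagonal matrix
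\[
\cK(w)=1+\sum_{j\ge0,\ 2^j\eta\le1}\im\cG(w,2^j\eta).
\]
By the spectral theorem $\|\cK\|_{\rm op}\le C/\eta$, and for $|\eta'|\ge\eta$
\begin{equation}\label{fact}
\cG(w,\eta')=\cK^{1/2}B\,\cK^{1/2}\quad\text{with }\|B\|_{\rm op}\le C .
\end{equation}

\subsection{Comparison.}
Let $s=N^{-\tau}$ with $0<\tau<1/2$. Let $\tilde X$ be the i.i.d.\ matrix built from
\[
\tilde x=\frac{\nu x}{1-s}+\sqrt s\,g .
\]
Here $\nu,x,g$ are independent, $\nu$ is a Bernoulli variable with mean $(1-s)^3$, and $g$ is a centered Gaussian. Under (C), $g$ has the covariance of $x$ as a vector in $\mathbb R^2$. Under (R), it is a standard complex Gaussian. In both cases $g$ contains a circular component of fixed positive variance. So $\tilde X=(X'+\sqrt tG)/\sqrt{1+t}$ with $t$ of order $s$ and $X'$ satisfying \eqref{iid}. The mixed moments of $x$ and $\tilde x$ agree up to order three, except that $\E\tilde x^2-\E x^2=-s$ under (R). Those of order four differ by $O(s)$.

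\begin{proposition}\label{gft}
Fix $\tau$, and let $\e$ be small enough. Let $F$ be a smooth compactly supported function of finitely many $y_\varphi,u_\varphi$, or a polynomial in finitely many $y_\varphi$. Then $\E F(X)-\E F(\tilde X)\to0$.
\end{proposition}

\begin{proof}
We may assume that $F$ is real. For $r\in[0,1]$, let $X^r$ have i.i.d.\ entries whose law is the mixture of those of $x$ and $\tilde x$, with weights $1-r$ and $r$. It satisfies \eqref{iid} uniformly. Write $\partial_{ab}=\partial/\partial X_{ab}$ and $b'=b+N$, so that $\partial_{ab}\cG=-\cG e_ae_{b'}^{\rm t}\cG$ and $\partial_{ab}\cL_\eta=\cG_{b'a}$.

\step{First step: interpolation.} By \eqref{ll1} and \eqref{ll3}, $\cK_{aa}\prec N^\e$, all entries of $\cG$ are $O_\prec(N^\e)$, and $y_\varphi\prec1$. By the resolvent expansion, these bounds persist when one entry of $X^r$ is replaced by any number of modulus at most $N^{-1/4}$. Now $u_\varphi$ is an integral of averages of products of two resolvent entries. So the derivatives of $F$ in $X_{ab},\bar X_{ab}$, up to order five, are $O_\prec(N^{C\e})$. On exceptional events they are bounded by a polynomial in $N$ and $\|X^r\|$.

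The derivative of $\E F(X^r)$ in $r$ is the sum over $a,b$ of the change in $\E F$ when the law of the entry $(a,b)$ is switched from $x$ to $\tilde x$. Expanding around $X_{ab}=0$ to fourth order gives
\begin{equation}\label{flow}
\frac{\rd}{\rd r}\E F(X^r)=\frac{\E\tilde x^2-\E x^2}N\sum_{a,b}\re\E\,\partial_{ab}^2F(X^r)+O(N^{C\e}s).
\end{equation}
In the first term we have put the entry $(a,b)$ back. This changes $\E\,\partial^2_{ab}F$ by $O(N^{-1+C\e})$, since the entry is centered. Under (C) the first term vanishes and the proof is complete.

\step{Second step: a cutoff in the real case.} For an integer $p\ge20/\e$, set
\[
\Theta(w,w')=N^{-1}\Tr\cK(w)\cK(w')^{\rm t},\qquad\Theta_*=\iint_{\Bd^2}(N^{-3\e}\Theta)^p .
\]
For the real matrix $X$, transposition turns the resolvent at $z$ into the resolvent at $\bar z$. Since $z_0\notin\mathbb R$, the bound \eqref{cex} and monotonicity of $\eta\im\cG$ give $\Theta\prec N^{2\e}$. So $\Theta_*(X)\le1/2$ is overwhelming. For any matrix, $\Theta$ is $N^3$-Lipschitz in $(w,w')$. Hence $\Theta_*\le1$ implies $\sup\Theta\le N^{4\e}$.

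Let $\chi$ be smooth, with values in $[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. We apply the first step to $F_*=F\chi(\Theta_*)$. Below, a prime refers to the point $w'$, and resolvents may be taken at any of the heights $\pm2^j\eta$. Each term in a derivative of $\Theta$ is $N^{-1}$ times a product of resolvent entries, and of either one entry of $\cG\cK'^{\rm t}\cG$ or two entries of $\cG\cG'^{\rm t}$, up to transposition and exchange of $w,w'$. By \eqref{fact} and
\begin{equation}\label{hs}
\|\cK^{1/2}(\cK'^{\rm t})^{1/2}\|^2=N\Theta,
\end{equation}
these derivatives are $O_\prec(N^{C\e})$ when $\Theta_*\le1$. The same holds for the derivatives of $\Theta_*$, because $\iint(N^{-3\e}\Theta)^j\le C$ for $j\le p$. Thus \eqref{flow} is valid for $F_*$.

\step{Third step: the second order term.} Suppose $\Theta_*\le1$, and let $E_1,E_2$ be the projections on the two blocks of $\C^{2N}$. They commute with $\cK$. Call a matrix \emph{admissible} if it equals $\cK(w)^{1/2}B\cK(w')^{1/2}$ for some $w,w'$ and $\|B\|_{\rm op}\le N^{C\e}$. By \eqref{fact} and \eqref{hs}, the matrices
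\[
\cG,\qquad N^{-1}\cG E_i\cG',\qquad N^{-2}\cG E_i\cG'E_j\cG,\qquad N^{-1}\cG\cK'^{\rm t}\cG
\]
are admissible. The chain rule writes $\partial_{ab}^2F_*$ as an integral, with coefficients independent of $a,b$ and of total mass $O_\prec(N^{C\e})$, of terms of two types. The first type is $\mathcal C_{b'a}\mathcal C'_{b'a}$ with $\mathcal C,\mathcal C'$ admissible. The second arises when one derivative falls on each factor of $\Theta$, and is $N^{-1}(\cG\cG'^{\rm t})_{b'b'}(\cG'^{\rm t}\cG)_{aa}$. Summing over $a,b$, and using \eqref{hs} and the Cauchy--Schwarz inequality,
\[
|\Tr E_2\mathcal CE_1\mathcal C'^{\rm t}|\le N^{1+C\e}\sup\Theta,\qquad N^{-1}|\Tr E_2\cG\cG'^{\rm t}|\,|\Tr E_1\cG'^{\rm t}\cG|\le CN\Theta^2 .
\]
So the first term of \eqref{flow} is $O(N^{C\e}s)$, and $\E F_*(X)-\E F_*(\tilde X)=O(N^{C\e}s)$. The case $F=1$ gives $\E(1-\chi(\Theta_*(\tilde X)))=O(N^{C\e}s)$. Since $F\prec1$, the cutoff can be removed.
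\end{proof}

\subsection{Proof of Theorem \ref{main}.}
We use the following diagonal argument twice. If countably many quantities tend to $0$ for each fixed $\tau$, they also do so along some sequence $\tau_N\to0$ with $N^{-\tau_N}\to0$. Along such a sequence, Proposition \ref{div} applies to $\tilde X$. Test functions $\varphi$ are taken in a countable $\mathbb Q[i]$-vector space containing a smooth cutoff for every pair of concentric rational disks.

\step{First step: eigenvalues.} By Lemma \ref{reg}, $y_\varphi-\sum\varphi(w_i)=\frac1{4\pi}\int\Delta\varphi\,h_\eta$ tends to $0$ in every $L^p$ at a polynomial rate, for both $X$ and $\tilde X$. Proposition \ref{gft} shows that the mixed moments of the sums $\sum\varphi(w_i)$ are asymptotically the same for the two matrices. By the diagonal argument, those of $X$ converge to the moments of the Ginibre process, which determine its law. So the $w_i$ converge to the Ginibre process, and the number of them in any disk has bounded moments. By the comparison, the same holds for $\tilde X$ with $\tau$ fixed.

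\step{Second step: removing the regularization.} We show that for both $X$ and $\tilde X$,
\begin{equation}\label{remove}
u_\varphi^{1/2}-N^{-1/2}\Big\|\sum\varphi(w_i)P_i\Big\|\to0\quad\text{in probability}.
\end{equation}
Let $\Bd'$ be the disk concentric with $\Bd$ whose radius is larger by one. By the first step, outside an event whose probability is small for large $M$, it contains at most $M$ of the $w_i$, counted with multiplicity, at mutual distances at least $1/M$. Let
\[
\varpi(w)=\prod_{w_i\in\Bd'}\frac{w-w_i}{{\rm diam}\,\Bd'},\qquad\eta_1=N^{-1-\e/20}.
\]
Then $\varpi(w)(X-z)^{-1}$ is holomorphic in $\Bd'$. So $\log^+(\eta_1|\varpi|/s_1)$ is subharmonic there, and it is bounded by $h_{\eta_1}/2$. By Lemma \ref{reg}, $\int_{\Bd'}h_{\eta_1}\to0$ in probability. The mean value inequality gives $(Ns_1)^{-1}\le2N^{\e/20}/|\varpi|$ on $\Bd$, with probability tending to one. Since the zeros of $\varpi$ are separated, $(Ns_1)^{-1}$ has norm at most $C_MN^{\e/20}$ in $L^{3/2}(\Bd)$.

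The singular value decomposition gives
\[
\|(X-z)^{-1}-\mathcal R_\eta\|^2=\sum_j\frac{\eta^4}{s_j^2(s_j^2+\eta^2)^2}\le\frac{\varkappa}{s_1^2},\qquad\varkappa=\sum_j\frac{\eta^2}{s_j^2+\eta^2}.
\]
We have $\varkappa\le h_\eta$, and $\varkappa\prec1$ by \eqref{ll1}. By H\"older's inequality, the difference in \eqref{remove} is at most $C_MN^{\e/20}(\int_\Bd\varkappa^{3/2})^{1/3}$. By Lemma \ref{reg}, the last integral is at most $N^{-\e/4}$ with probability tending to one. This proves \eqref{remove}.

\step{Third step: conclusion.} We combine \eqref{remove}, Proposition \ref{gft} and the diagonal argument. By polarization, the variables
\[
\sum_i\varphi(w_i),\qquad\sum_{i,j}\varphi(w_i)\overline{\varphi'(w_j)}\,\Sv_{ij}
\]
for $X$ converge jointly in law to their analogues for the array of Proposition \ref{div}. By Skorokhod's theorem we may assume that the convergence is almost sure. The limiting points have distinct moduli, so $w_i\to w_i^\infty$. Choose $\varphi$ equal to $1$ near $w_i^\infty$ and vanishing near all other limiting points, and choose $\varphi'$ in the same way for $w_j^\infty$. This gives $\Sv_{ij}\to\Sv^\infty_{ij}$. Finally, the moment bounds of the first step make the sums in \eqref{corr} uniformly integrable, and \eqref{corr} follows.\hfill$\square$

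\section{Pairs of eigenvalues}\label{sec:pair}

\begin{proof}[Proof of Theorem \ref{pair}]
By invariance of $\rho_2$ we can reduce to
\[
T=\begin{pmatrix}w_1&a\\0&w_2\end{pmatrix},\qquad q=\begin{pmatrix}\sqrt{p_1}&q_{12}\\0&\sqrt{p_2}\end{pmatrix},\qquad T'=\begin{pmatrix}w_1&b\\0&w_2\end{pmatrix}.
\]
With $\omega=w_1-w_2$, the relation $qT=T'q$ reads $q_{12}=(\sqrt{p_1}a-\sqrt{p_2}b)/\omega$. Then
\[
\Pi_1q^{-1}=\frac1{\sqrt{p_1}}\begin{pmatrix}1&b/\omega\\0&0\end{pmatrix},\qquad\Pi_2q^{-1}=\frac1{\sqrt{p_2}}\begin{pmatrix}0&-a/\omega\\0&1\end{pmatrix},
\]
which gives \eqref{pairS}. For ordered pairs, the Schur decomposition turns $2\,\rd T$ into $\pi r\,\rd^2w_1\rd^2w_2\rd^2a$. The QR decomposition turns $\rd q$ into $\pi^3p_1\rd p_1\rd p_2\rd^2q_{12}$, and $\rd^2q_{12}=p_2r^{-1}\rd^2b$.

The density $\rho_2$ is unchanged by translations and rotations of $T$, so we take $w_2=0$ and $\omega>0$. The integrand of $\mathcal I$ is invariant under left and right multiplication of $\Omega$ by ${\rm U}(2)\times{\rm U}(2)$. By the cosine-sine decomposition, $\Omega$ reduces to two plane rotations, whose squared cosines $x,y$ have density $6(x-y)^2$ on $[0,1]^2$. We have $\Tr Z\Omega Z^*\Omega^*=r(x+y)$, and the determinant splits as $f(x)f(y)$. With $c=\sqrt x$ and $d=\sqrt{1-x}$,
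\[
f(x)=\det\begin{pmatrix}cM_{11}&dM_{12}\\-dM_{21}&cM_{22}\end{pmatrix},\qquad M_{ij}=qq^*+(T'-w_i)(T'-w_j)^* .
\]
The range of $T'-w_1$ is spanned by $v=(b,-\omega)^{\rm t}$, and that of $T'-w_2$ by $e_1$. So this matrix is a rank two perturbation of $qq^*\otimes\left(\begin{smallmatrix}c&d\\-d&c\end{smallmatrix}\right)$. Using $q^{-1}v=(a,-\omega)^{\rm t}/\sqrt{p_2}$ and $q^{-1}e_1=e_1/\sqrt{p_1}$, the matrix determinant lemma gives
\[
f(x)=(p_1p_2)^2\det\left(1+\begin{pmatrix}c&d\bar b\\-db&c(r+|b|^2)\end{pmatrix}\begin{pmatrix}c(r+|a|^2)/p_2&-d\bar a/\sqrt{p_1p_2}\\da/\sqrt{p_1p_2}&c/p_1\end{pmatrix}\right)=p_1p_2\,g(x).
\]
Inserting this in \eqref{rho}, with $c_2=1/(12\pi^8)$, and dividing by the Ginibre pair correlation $\pi^{-2}(1-e^{-r})$, we obtain \eqref{pairD}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{limits}]
As $r\to\infty$, substitute $x=1-x'/r$ and $y=1-y'/r$. Then $g/r^2\to1$, the double integral tends to $2$, and \eqref{pairD} converges pointwise to $\pi^{-2}p_1p_2e^{-p_1-p_2-|a|^2-|b|^2}$.

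As $r\to0$, substitute $\sqrt{p_2}\,b=\sqrt{p_1}\,a-\sqrt r\,b'$ and $|a|^2=up_2$. Then $g\to p_1p_2(1+u)^2$. The density of $(p_1,p_2,u,b',\arg a)$ converges pointwise to
\[
\frac{(p_1p_2)^3(1+u)^4}{24\pi^2}\,e^{-(p_1+p_2)(1+u)-|b'|^2},
\]
whose marginal in $u$ is $3(1+u)^{-4}$. Both limits are probability densities, so Scheff\'e's lemma and \eqref{pairS} conclude the proof.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

\subsection{Quoted results.}
In this section $z$ ranges over a compact subset of the open unit disk, and we regard $\cG$ and $\cL_\eta$ as functions of $z$. Unless stated otherwise, $X$ is any matrix satisfying \eqref{iid}, with a law that may depend on $N$. It is classical that $\|X\|_{\rm op}\le C$ is overwhelming. Let $v>0$ solve $v((\eta+v)^2+|z|^2)=\eta+v$, and set
\[
\ell(z,\eta)=\log(|z|^2+(\eta+v)^2)-v^2 .
\]
Then $\partial_\eta\ell=2v$. By the implicit function theorem, $\ell$ is smooth up to $\eta=0$, and $\ell=|z|^2-1+2\eta\sqrt{1-|z|^2}+O(\eta^2)$.

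The local law \cite[Theorem 5.2]{AEK} states that for any $\xi>0$ and $\eta\ge N^{-1+\xi}$, the entries of $\cG$ are $O_\prec(1)$ and $(2N)^{-1}\Tr\cG=iv+O_\prec((N\eta\max(1,\eta))^{-1})$. Monotonicity of $\eta\im\cG$ and integration in $\eta$ give
\begin{align}
\im\cG_{aa}&\prec\max(1,(N\eta)^{-1})&&(0<\eta\le1),\label{ll1}\\
\cL_\eta&=N\ell(z,\eta)+O_\prec(1)&&(N^{-1}\le\eta\le1),\label{ll2}\\
\cL_\eta&=N\ell(z,N^{-1})+O_\prec(1)&&(N^{-D}\le\eta\le N^{-1},\ D\text{ fixed}).\label{ll3}
\end{align}
For the last line, use $\sum_jN^{-2}/(s_j^2+N^{-2})\prec1$, which follows from \eqref{ll1}. By a grid argument, these bounds hold simultaneously in $z$ and $\eta$. In particular $y_\varphi\prec1$, because $N\int\Delta\varphi\,\ell\,\rd^2w=\int\varphi\,\Delta_z\ell\,\rd^2w=O(1)$.

For real $X$ and $|z_1-z_2|$ bounded below, the two-resolvent local law of \cite[Section 3]{CEX} gives
\begin{equation}\label{cex}
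N^{-1}\Tr\im\cG(z_1,\eta_1)\im\cG(z_2,\eta_2)\prec1\qquad(N^{-1+\xi}\le\eta_1,\eta_2\le1).
\end{equation}
For a fixed entry law and any $D$, there is $D'$ such that $\mathbb P(s_1(X-z)\le N^{-D'})\le N^{-D}$ for large $N$ \cite[Theorem 2.1]{TV08}. For $A=H+\sqrt tG$ with $H$ deterministic, and any open set $\Bd$ of area $|\Bd|$, we have from \cite{BKMS}
\begin{equation}\label{bkms}
\mathbb P(s_1(A)\le y)\le\frac{N^2y^2}t,\qquad\E\sum_{\zeta_i\in\Bd}\Ov_{ii}\le\frac{N^2|\Bd|}{\pi t}.
\end{equation}

\subsection{Consequences.}

\begin{lemma}\label{param}
The properties of $H=X'-\sqrt{1+t}\,z_0$ listed in and before \eqref{par} hold on an overwhelming event.
\end{lemma}

\begin{proof}
The bound on the Gram matrix follows from $\langle X'\rangle\to0$, $\langle X'^2\rangle\to0$ and $\langle X'X'^*\rangle\to1$, which hold on an overwhelming event by moment estimates. Let $\ell_N=\cL_\eta/N$ for the matrix $X'$, with $\eta$ of order $t$. Its third derivatives in $(z,\eta)$ are $O(K)$. By \eqref{ll2} and finite differences of step $N^{-1/3}$, the derivatives of $\ell_N-\ell$ of order at most two are $O_\prec(N^{-1/3})$. At $z=\sqrt{1+t}\,z_0$ and with $\theta=\eta^2$,
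\[
\partial_\eta\ell_N=2\eta\langle\sR\rangle,\quad\partial_\eta^2\ell_N=2\langle\sR\rangle-4\eta^2\sfb,\quad\partial_\eta\partial_{\bar z}\ell_N=2\eta\sfc,\quad\partial_z\partial_{\bar z}\ell_N=\theta\sfd .
\]
The first identity shows that $t\langle\sR\rangle=1$ has a root $\eta\sim t\sqrt{1-|z_0|^2}$, which is unique by monotonicity. The others show that $\sfb$ is of order $t^{-3}$, that $\sfc=O(t^{-1})$ and that $\theta\sfd\to1$.
\end{proof}

\begin{lemma}\label{small}
For $0<y\le1$ and any $\xi>0$, $\mathbb P(s_1(X-z)\le y/N)\le N^\xi(y+N^{-1/2})$ for large $N$.
\end{lemma}

\begin{proof}
We use distances between columns, as in \cite{RV}. Let $M=X-z$ and $\eta=1/N$. Let $n_j$ be a unit vector orthogonal to all columns of $M$ except the $j$th, chosen as a function of those columns. Put $d_j=n_j^*Me_j$.

Suppose $s_1\le y/N$, with unit right singular vector $v$. Then $|v(j)|^2\le2\eta\im\cG_{j'j'}\prec1/N$. So, outside a negligible event, at least $N^{1-\xi}$ indices satisfy $|v(j)|\ge1/(2\sqrt N)$. For these, $n_j^*Mv=v(j)d_j$ gives $|d_j|\le2y/\sqrt N$. Since $M^*n_j=\bar d_je_j$,
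\[
n_j=\eta^2(MM^*+\eta^2)^{-1}n_j+\bar d_j(MM^*+\eta^2)^{-1}Me_j .
\]
Hence $|n_j(a)|\le(\eta\im\cG_{aa})^{1/2}+|d_j||\cG_{aj'}|\prec N^{-1/2}$, by \eqref{ll1} and \eqref{fact}.

Now condition on an $n_j$ with $\|n_j\|_\infty\le N^{-1/2+\xi}$. Then $\sqrt Nd_j$ is a constant plus $\sum_a\overline{n_j(a)}x_{aj}$. The real or the imaginary part of this sum has variance at least $1/2$. By the Berry--Esseen theorem, $|d_j|\le2y/\sqrt N$ has probability at most $C(y+N^{-1/2+\xi})$. Markov's inequality for the number of such indices proves the lemma, as $\xi$ is arbitrary.
\end{proof}

\begin{lemma}\label{reg}
Let $X$ have a fixed entry law, or have a Ginibre component of variance at least $N^{-1}$. Let $\Bd$ be a disk and $\eta=N^{-1-\e}$, with $0<\e<1/2$. Then the number of $w_i$ in $\Bd$ is $O_\prec(1)$, and
\[
\int_\Bd h_\eta\,\rd^2w\prec1,\qquad\E\int_\Bd h_\eta\,\rd^2w\le N^{-\e/3}\quad\text{for large }N .
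\]
\end{lemma}

\begin{proof}
Since $\cL_0=\sum_i\log|\lambda_i-z|^2$, the norm of $h_\eta$ in $L^2(\Bd)$ is at most $N^C\log(2+\|X\|)$. By \cite{TV08} or \eqref{bkms}, the expected area of $\{w\in\Bd:s_1\le N^{-D'}\}$ is at most $N^{-D}$ for $D'$ large. By the Cauchy--Schwarz inequality, this set contributes a negligible amount to the expectation of the integral.

By \eqref{ll1}, $\sum_j(s_j^2+N^{-2})^{-1}\prec N^2$. So $h_\eta\prec1$ when $s_1\ge N^{-D'}$, and $h_\eta\le\eta^2\sum s_j^{-2}\prec N^{-\e}$ when $s_1\ge N^{-1-\e/2}$. The two bounds on the integral follow, the second one by Lemma \ref{small} with $y=N^{-\e/2}$. Finally $\sum\varphi(w_i)=y_\varphi-\frac1{4\pi}\int\Delta\varphi\,h_\eta\prec1$ for a smooth compactly supported $\varphi\ge1_\Bd$.
\end{proof}

\end{document}
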